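\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\M}{{\overline{\mathcal M}}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\MU}{{\bf MU}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Res}{{\mathcal R}}
\newcommand{\Tow}{{\mathcal T}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\begin{document}

\title{Quantum cobordism over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define Gromov-Witten classes in the integral complex cobordism of any
closed symplectic manifold, and prove splitting and genus reduction
formulas for them. They give a commutative, associative, unital quantum
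product. The main tool is a multiplicative retraction from the bordism of
derived orbifolds to the bordism of manifolds, which comes from a
resolution of singularities that commutes with products.
\end{abstract}

\maketitle

\section*{Introduction}

This paper shows that quantum cohomology exists with coefficients in
complex cobordism itself. No prime has to be inverted or completed, and
the target $V$ can be any closed symplectic manifold.

Morava \cite{Mor} proposed such a theory in $MU\otimes\Q$, for simply
connected smooth projective $V$. Assuming that the stacks of stable maps
are local complete intersections over $\M_g^n\times V^n$, he formulated a
splitting theorem and deduced a homotopy commutative and associative
product. He left the existence of a unit open. With no such assumption, we
construct integral classes $\tau_g^n\in MU^*_\Lambda(\M_g^n\times V^n)$,
and prove (Theorem \ref{split}) that
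$$\mu^*\tau_g^n=\Tr_{V\times V}\bigl(\tau'\cdot\Pi(z,w)\bigr)$$
for every gluing map $\mu$, separating or not. Here $\tau'$ is the class
belonging to the curve before gluing, $z$ and $w$ are the Euler classes of
the tangent lines at the glued points, and $\Pi$ is a deformation of the
class of the diagonal which depends only on $V$. The resulting product has
a unit (Corollary \ref{ring}). Since $MU$ is universal, the formulas hold
in every commutative complex-oriented theory. In \cite[Prop.~2.1]{Mor} the
diagonal is not deformed; we will see in \S 3.5 that the deformation,
including its dependence on $z$ and $w$, is necessary even when $V$ is a
point.

Much has been learned since \cite{Mor}. Givental \cite{Giv} and Lee
\cite{Lee} found that the pairing must be deformed in quantum $K$-theory,
and Coates and Givental \cite{CG} developed rational quantum cobordism
using virtual classes. The closest results to ours are those of
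\cite{AMS} and \cite{AB}. Abouzaid, McLean and Smith \cite{AMS} construct
quantum products for all closed symplectic manifolds in $K$-theory, and in
$K(n)$-local theories at odd primes. In that generality they prove a
splitting axiom for corrected fundamental classes, but not genus
reduction. Their method rests on a Poincar\'e duality for orbifolds which
fails in $MU$. Abouzaid and Bai \cite{AB} do define invariants in $MU$, by
constructing a retraction from derived orbifold bordism to $MU_*$. They
point out that their resolution procedures fail to respect Cartesian
products, and ask whether there is an $E_\infty$ retraction. Compatibility
with products is what a splitting formula needs. For invariants in
ordinary integral homology it was proved by Bai and Xu \cite{BX1,BX2}.

The argument runs as follows. After a section of conventions, we construct
in \S 2 a retraction which does respect products. This answers the
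question of Abouzaid and Bai at the level of multiplicative homology
theories; we do not prove an $E_\infty$ statement. The use of the
universal zero set of equivariant polynomials goes back to Fukaya and Ono
\cite{FO}, Parker \cite{Par}, and Bai and Xu, and the idea of resolving it
is taken from \cite{AB}. What is new is the resolution (Appendix I),
together with a complexification argument which removes the need for
transversality on orbifolds. In \S 3 we prove a formula, in equivariant
cobordism, for a normal crossing divisor with ordered branches. It moves
every correction term into the pairing, and it applies to nonseparating
nodes as well.

For general symplectic $V$ we quote the global Kuranishi charts described
in \S 1.4. For projective $V$, the setting of \cite{Mor}, Appendix II
constructs the charts algebraically.

\section{Notation and conventions}

\subsection{}
Let $(V,\omega)$ be a closed symplectic manifold of real dimension $2d$,
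with a tame almost complex structure $J$. For a finite complex $X$, the
homogeneous elements of $MU^*_\Lambda(X)$ are the homogeneous series
$$\sum a_{\alpha,k}\,q^\alpha v_{(k)},\qquad a_{\alpha,k}\in MU^*(X),\quad
\alpha\in H_2(V,\Z),\quad \omega(\alpha)\geq0,\quad k\geq0,$$
having finitely many terms with $\omega(\alpha)+k$ below any given bound.
Here $q^\alpha$ has degree $2\langle c_1(V),\alpha\rangle$, and the
$v_{(k)}$ are divided powers of a variable $v$ of degree two, so that
$v_{(i)}v_{(j)}=\binom{i+j}{i}v_{(i+j)}$. As in \cite{Mor}, $v$ counts
extra marked points; discarding the terms with $k>0$ gives the small
quantum theory. This cohomology theory is even and Landweber exact. We
write $\MU_\Lambda$ for its ring spectrum, and
$\MU_\Lambda(V)=F(V_+,\MU_\Lambda)$.

We identify the bordism and cobordism of a closed stably complex manifold.
Pushforward along factors of $V$ is written $\Tr$, and $e(L)$ is the Euler
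class of $L$. For $2g-2+n>0$, $\M_g^n$ is the orbifold of stable curves. A
class in $MU^*_\Lambda(\M_g^n\times V^n)$ will mean a rule which assigns
to each smooth map $S\to\M_g^n$ from a closed stably complex manifold a
class in $MU^*_\Lambda(S\times V^n)$, naturally in $S$. [Every finite
complex is a homotopy retract of such a manifold, so this is the cobordism
of the classifying space, modulo phantom classes.]

\subsection{}
Orbifolds are quotients of manifolds by compact Lie groups acting with
finite isotropy, not necessarily effectively, and $|U|$ is the space
underlying $U$. A \emph{chart} $(U,E,s)$ consists of an orbifold, a real
vector bundle over it, a continuous section, and a stable complex
structure on $TU-E$. It is \emph{compact} if $s^{-1}(0)$ is compact. We
will shrink $U$ around $s^{-1}(0)$ without comment. To \emph{stabilize} by
a vector bundle $Q$ is to replace $U$ by the total space of $Q$, $E$ by
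$E\oplus Q$, and $s$ by its sum with the tautological section. Compact
charts with a map $|U|\to X$, modulo shrinking, stabilization and bordism,
form the derived orbifold bordism group $D_*(X)$, graded by
$\dim U-{\rm rank}\,E$ \cite{Pardon}. In \cite{AB} it is called
$d\Omega^U_*(R(X))$.

A \emph{virtual structure} on a compact orbispace $M$ is a chart with zero
set $M$, up to shrinking, stabilization, and bordisms with zero set
$M\times[0,1]$. A map from $M$ to a manifold $X$ then defines a class
$[M]\in D_*(X)$.

Let $B'\to B$ be a proper representable immersion of smooth stacks, with
stably complex normal bundle $\nu$, and let $M\to B$ be continuous. Then
$M'=M\times_BB'$ has an \emph{induced} virtual structure. Indeed $M'$ is
immersed in $U$, so it is embedded in an orbifold $U'$ \'etale over $U$.
Extend $\nu$ to $U'$. Choose a section $t$ which on $s^{-1}(0)$, near each
point of $M'$, has the form $\sum t_ig_i$, where the $t_i$ are local
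equations of $B'$ and the $g_i$ are a continuous frame of $\nu$, dual to
the $dt_i$ along $M'$. Such sections form a nonempty convex set, and we
take the chart $(U',E\oplus\nu,(s,t))$. Since this only juxtaposes
equations, it is transitive and compatible with products. Applied to
diagonals and graphs, it defines fiber products, and pullbacks in $D_*$
along maps of closed stably complex manifolds.

\subsection{}
$MU^*_K$ denotes tom Dieck's equivariant cobordism \cite{tD} for a compact
Lie group $K$. It has Thom isomorphisms for complex bundles, pullbacks
along group homomorphisms, and isomorphisms $MU_K^*(K/K')=MU_{K'}^*$. If
$\xi$ is a coordinate character of a torus $\T^r$, restriction to
$\ker\xi$ is split surjective, so the Gysin sequence becomes
\begin{equation}\label{gysin}
0\to MU_{\T^r}^{*-2}\xrightarrow{\;e(\xi)\;}MU^*_{\T^r}\to
MU^*_{\ker\xi}\to0 .
\end{equation}

These classes act on charts by the Pontryagin-Thom construction. Let
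$(U,E,s)$ be a chart, $P\to U$ a principal $K$-bundle, and $P\to O$ an
equivariant map to a $K$-manifold. Let $H\subset O$ be closed and
invariant, and suppose that the part of $s^{-1}(0)$ lying over $H$ is
compact. Near the relevant compact subset of $O$, a class
$\theta\in MU_K^{2*}(O,O-H)$ is represented by an equivariant map from
$O_+\wedge S^W$ to the Thom space of a complex bundle $\gamma$, constant
outside a small neighborhood of $H$; here $W$ is a complex representation.
The part of $P\times_KW$ not sent to the basepoint carries an evident
section of $E\oplus\gamma$. This is a compact chart, denoted
$\theta\cap(U,E,s)$. Its bordism class is additive in $\theta$, and the
construction is compatible with products and pullbacks. The Thom class of
a complex bundle, pulled back by a section, acts by adding that section to
the equations. Consequently the Gysin image of a class $c$ under a proper
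immersion $O'\to O$ with complex normal bundle acts by imposing the
equations of $O'$ and then capping with $c$.

When $O=H$ is a point and $K=\T^r$, the bundle $P$ amounts to line bundles
$\lambda_1,\dots,\lambda_r$, and we write
$\theta(\lambda_1,\dots,\lambda_r)\cap[M]$.

\subsection{}
Let $\M_g^n(V,\alpha)$ be the compact orbispace of stable $J$-holomorphic
maps. It maps to $V^n$, and to the smooth stack $\fM_g^n$ of all marked
nodal curves. We use the following facts.

\begin{enumerate}
\item[(C1)] $\M_g^n(V,\alpha)$ has a virtual structure of complex
dimension $(d-3)(1-g)+n+\langle c_1(V),\alpha\rangle$, invariant under
permutations of the marked points. For $g=0$ and $\alpha=0$ it is that of
the manifold $\M_0^n\times V$.
\item[(C2)] The pullback of $\M_g^n(V,\alpha)$ along a gluing map
$\prod\fM_{g_i}^{n_i}\to\fM_g^n$ is the disjoint union, over
$\sum\alpha_i=\alpha$, of the fiber products of the
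$\M_{g_i}^{n_i}(V,\alpha_i)$ over one copy of $V$ for each node. The
virtual structures induced by these two descriptions agree.
\item[(C3)] A path of tame almost complex structures gives a bordism of
charts, whose zero set is the parametrized moduli space.
\end{enumerate}

These are properties of the global Kuranishi charts of \cite[\S 4]{AMS};
see also \cite{AMS0,HS}. By transitivity (C2) reduces to the case of one
node. It is then the comparison of charts behind the splitting axiom in
\cite{AMS}, and behind the splitting and genus reduction axioms in
\cite{Hir}. [Both sides are thickenings of the same Cauchy-Riemann
equation, and the sum of two thickenings is a stabilization of each. The
stable complex structure always comes from deforming the linearized
operator to its complex-linear part.] We need (C3) only to see that our
classes are independent of $J$.

\section{From derived orbifolds to manifolds}

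\subsection{}
The purpose of this section is to prove the following result.

\begin{theorem}\label{rho}
There are homomorphisms $\rho:D_*(X)\to MU_*(X)$, natural in $X$, such
that
\begin{enumerate}
\item[(i)] $\rho$ sends a closed stably complex manifold to its own class;
\item[(ii)] $\rho(a\times b)=\rho(a)\times\rho(b)$;
\item[(iii)] $\rho$ commutes with pullback along maps of closed stably
complex manifolds.
\end{enumerate}
\end{theorem}

Call a complex analytic space \emph{locally algebraic} if each of its
germs is isomorphic to a germ of a variety. The next statement is proved
in Appendix I.

\begin{proposition}\label{res}
Every normal, locally algebraic space $Z$ has a proper modification
$\Res Z\to Z$ with $\Res Z$ smooth, in such a way that $\Res$ commutes
with open embeddings, $\Res Z=Z$ when $Z$ is smooth, and
$\Res(Z_1\times Z_2)=\Res Z_1\times\Res Z_2$.
\end{proposition}

\subsection{}
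Let $U$ be a complex orbifold and $F$ a holomorphic vector bundle on it.
By \emph{generators} of $F$ we mean global holomorphic sections
$f_1,\dots,f_m$ which generate the coherent sheaf, on $|U|$, of invariant
holomorphic sections. Their values at $x$ span the subspace of $F_x$ fixed
by the isotropy group. In this subsection all bundles are assumed to have
generators. Let $Z=Z(U,F)$ be the normalization of the closure, in
$|U|\times\C^m$, of
$$\Bigl\{(x,p)\;:\;x\mbox{ has trivial isotropy, }\ \sum p_if_i(x)=0\Bigr\}.$$
It is empty or of pure complex dimension $\dim U-{\rm rank}\,F+m$.

The space $Z$ is locally algebraic. Near a point, $(U,F)$ is given by two
representations of a finite group, so the module of invariant germs has a
minimal system of polynomial generators. Over a local ring, any system of
generators is carried by an invertible matrix to a given minimal system
followed by zeros. This matrix gives a linear change of the coordinates
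$p$ which makes $Z$ algebraic.

Let $s$ be a \emph{continuous} section of $F$ with compact zero set.
Homotopies of sections will always have compact total zero set. Suppose
first that $s=\sum\sigma_if_i$ for a continuous map $\sigma:|U|\to\C^m$.
The zeros of
$$p-\sigma(x):\Res Z\longrightarrow\C^m$$
lie over zeros of $s$, so they form a compact set, because
$\Res Z\to|U|\times\C^m$ is proper. Since $\Res Z$ is a complex manifold,
a small perturbation turns this zero set into a closed stably complex
manifold. Denote its class by $\langle U,F,s\rangle\in MU_*(|U|)$.

A general $s$ takes values in the fixed subspaces. By a partition of unity
we can therefore choose $\sigma$ with $|\sum\sigma_if_i-s|<|s|$ outside
any given compact neighborhood of $s^{-1}(0)$. Then $s$ is homotopic to
$\sum\sigma_if_i$. The same approximation applies to a homotopy, relative
to its ends. Thus $\langle U,F,s\rangle$ is defined for every $s$, and is
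invariant under homotopy and shrinking.

\begin{lemma}\label{hol}
The class $\langle U,F,s\rangle$ has the following properties.
\begin{enumerate}
\item[(a)] It is independent of the generators.
\item[(b)] It is unchanged by stabilization by a holomorphic bundle.
\item[(c)] It is multiplicative under Cartesian products.
\item[(d)] Let $\nu$ be a holomorphic bundle on whose fibers the isotropy
groups act trivially. If $s=\sum\sigma_if_i$, and $t$ is a section of
$\nu$ such that $(s,t)$ has compact zero set, then
$\langle U,F\oplus\nu,(s,t)\rangle$ is the class cut out by $(p-\sigma,t)$
on $\Res Z(U,F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following consequence of Proposition \ref{res}. Suppose that
$b:Z'\to\C^l$ has fiber $Z$ over $b^0$, and that near each point of $Z$ it
is isomorphic to the projection $Z\times\C^l\to\C^l$, by an isomorphism
which is the identity on $Z$. Then $\Res Z'\to\C^l$ is a submersion along
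its fiber over $b^0$, and this fiber is $\Res Z$. Hence equations
$(h,b-b^0)$ on $\Res Z'$ define the same class as the equations $h$ on
$\Res Z$.

(a) It suffices to add one generator $f_{m+1}$, and to take
$\sigma_{m+1}=0$. Locally on $|U|$ we have $f_{m+1}=\sum a_if_i$, and
$p_i\mapsto p_i+a_ip_{m+1}$ identifies the new space with $Z\times\C$.
Apply the remark above to $b=p_{m+1}$.

(b) Let $U'$ be the total space of $Q$. Choose generators $f_1,\dots,f_m$
of $F$ and $h_1,\dots,h_l$ of $Q$ over $U'$, with $h_1$ the tautological
section. We may assume that $s=\sum\sigma_if_i$. The new section $(s,h_1)$
then has coefficients $(\sigma,b^0)$, where $b^0=(1,0,\dots,0)$. Put
$$Y=\Bigl\{(x',b)\in U'\times\C^l\;:\;\sum b_jh_j(x')=0\Bigr\}.$$
Its fiber over $b^0$ is the zero section $U$. Near this fiber $Y$ is a
suborbifold, with the same isotropy groups as the ambient orbifold, and
$b:Y\to\C^l$ is a submersion. The $f_i$ restrict to generators on $Y$ and
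on $U$, since invariant germs extend by averaging. Over a neighborhood of
this fiber the definitions give $Z(U',F\oplus Q)=Z(Y,F)$.

By the equivariant submersion theorem, $(Y,F)$ is locally isomorphic to
$(U,F)\times\C^l$ over $\C^l$. In such coordinates the $f_i$, and the
pullbacks of their restrictions to $U$, are two systems of generators
which agree at $b^0$. They differ by a matrix of invariant functions equal
to the identity at $b^0$. Thus $Z(Y,F)$ is locally $Z(U,F)\times\C^l$, and
the remark applies again.

(c) Generators for the two factors together generate for the product. A
point of the product has trivial isotropy exactly when both components do,
and closure and normalization commute with products. So $Z=Z_1\times Z_2$,
and $\Res Z=\Res Z_1\times\Res Z_2$.

(d) Generators of $\nu$ define a surjection $\C^l\to\nu$ of vector bundles
on $|U|$; let $\nu'$ be its kernel. Then $Z(U,F\oplus\nu)$ is the total
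space of $\nu'$ over $Z(U,F)$, and the same holds after applying $\Res$.
Split $\C^l=\nu'\oplus\nu$ continuously. The additional equations are then
the tautological section of $\nu'$, and $-t$.
\end{proof}

\subsection{}
We now prove Theorem \ref{rho}. Let $(U,E,s)$ be a compact chart of even
dimension. Since
$$TU-E=TU\otimes\C-(E\oplus TU),$$
its stable complex structure amounts to one on $F=E\oplus TU$. Call the
chart \emph{adapted} if this is given by an actual complex structure on
$F$. Stabilizing by a real bundle $Q$ replaces $F$ by
$F\oplus(Q\otimes\C)$, and every complex bundle is a summand of some
$Q\otimes\C$. Hence every chart has an adapted stabilization. Any two of
these have a common further stabilization, on which the two complex
structures are homotopic.

Manifolds and vector bundles with a smooth action of a compact Lie group
have compatible real-analytic structures, and equivariant smooth maps can
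be $C^\infty$-approximated on compact sets by equivariant analytic ones
\cite{MS}. So, near the zero set of an adapted chart, $(U,F)$ has an
analytic structure, unique up to an isomorphism isotopic to the identity.
[Two presentations of $U$ as a quotient are compared through their fiber
product.] Let $U_\C$ be the germ of the complexification of $U$, and
extend $F$ holomorphically to it. Identify $U_\C$ smoothly with a
neighborhood of the zero section of $TU$, and put
$$\hat s(x,y)=(s(x),y)\in E_x\oplus T_xU=F_x .$$
As a smooth chart, $(U_\C,F,\hat s)$ is the stabilization of $(U,E,s)$ by
$TU$.

The bundle $F$ has generators near the zero set. By Nakayama's lemma,
sections generate at $x\in U$ as soon as they span the invariant jets of
some sufficiently high order. Holomorphic jets on $U_\C$ at $x$ are the
same as smooth jets on $U$. These are spanned by smooth global sections,
and hence by analytic ones, which extend to $U_\C$. Coherence and
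compactness give finitely many sections which generate near $s^{-1}(0)$.
The same argument applies to any analytic complex bundle on $U$. Define
$$\rho(U,E,s)=\mbox{the image of }\langle U_\C,F,\hat s\rangle
\mbox{ in }MU_*(X).$$

Suppose we change the analytic structure or the tubular neighborhood, or
change the complex structure of $F$ by a homotopy. Then $(U_\C,F)$ changes
by an isomorphism, while $\hat s$ and the map to $X$ change by homotopies.
Stabilizing an adapted chart by $Q$ stabilizes $(U_\C,F,\hat s)$ by the
holomorphic extension of $Q\otimes\C$. By Lemma \ref{hol}(a,b), $\rho$ is
therefore well defined, and invariant under shrinking, stabilization and
homotopy of $s$.

This implies invariance under bordism. Given a bordism $(U,E,s)$ from
$U_0$ to $U_1$, attach collars $U_0\times(-\infty,0]$ and
$U_1\times[1,\infty)$, and extend the collar coordinate to a function $h$
taking values in $[0,1]$ on $U$. The sections $(s,h-c)$ of $E\oplus\R$,
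for $-1\leq c\leq2$, form a homotopy between stabilizations of the two
ends.

Additivity and naturality are clear. In even degrees (ii) follows from
Lemma \ref{hol}(c), and (i) follows from Lemma \ref{hol}(d) with $F=0$.
Now give $S^1$ its bounding structure. If $a$ has odd degree, then
$\rho(a\times[S^1])\in MU_*(X\times S^1)$ projects to zero in $MU_*(X)$.
It therefore equals $\rho(a)\times[S^1]$ for a unique class $\rho(a)$.
Multiplying odd classes by circles proves (i) and (ii) in all degrees.

For (iii), factor the map as an embedding in $X\times S^r$ with complex
normal bundle $\nu$, followed by the projection. Pullback along the
projection is the product with $[S^r]$. Pullback along the embedding adds
an equation with values in $\nu$, and the isotropy groups act trivially on
$\nu$ because it is pulled back from a space. After multiplying by a
circle if necessary, Lemma \ref{hol}(d) applies. \qed

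\section{The integral field theory}

\subsection{}
For a map $S\to\M_g^n$ as in \S 1.1, put
$$\tau_g^n(S)=\sum_{\alpha,k}\rho\bigl[S\times_{\M_g^n}
\M_g^{n+k}(V,\alpha)\bigr]\,q^\alpha v_{(k)}
\ \in\ MU_\Lambda^{2d(n+g-1)}(S\times V^n).$$
The sum converges by Gromov compactness. It is natural in $S$ by Theorem
\ref{rho}(iii), equivariant for permutations of the marked points by (C1),
and independent of $J$ by (C3). If one of the fiber products has the
virtual structure of a manifold, the corresponding coefficient is the
cobordism class of that manifold, as in \cite[\S 2.1]{Mor}.

Let $\mu:\M'\to\M_g^n$ be a gluing map, where $\M'$ is either
$\M_{g_1}^{n_1+1}\times\M_{g_2}^{1+n_2}$ or $\M_{g-1}^{n+2}$. Let
$$\tau'\in MU^*_\Lambda(\M'\times V^n\times V\times V)$$
be $\tau_{g_1}^{n_1+1}\times\tau_{g_2}^{1+n_2}$ or $\tau_{g-1}^{n+2}$
respectively. Let $L_1$ and $L_2$ be the tangent lines at the two points
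to be glued.

\begin{theorem}\label{split}
For every closed symplectic manifold $V$ there is a series
$\Pi(z,w)\in MU^*_\Lambda(V\times V)[[z,w]]$ of degree $2d$, equal to the
class of the diagonal up to terms with $\omega(\alpha)+k>0$, such that
$$\mu^*\tau_g^n=\Tr_{V\times V}\bigl(\tau'\cdot\Pi(e(L_1),e(L_2))\bigr)$$
for every gluing map $\mu$, in every genus.
\end{theorem}

The formula for gluing several pairs of points follows by iteration.

\subsection{}
The preimage of $\M'$ in a space of stable maps is a divisor with normal
crossings. On a manifold, the class of a strict normal crossing divisor
can be expanded using the formal group law \cite[\S 3.1]{LM}. That
expansion is not available here: Euler classes on orbifolds need not be
nilpotent, and the divisor may cross itself. Its branches are linearly
ordered, however, and this leads to a finite formula.

\begin{lemma}\label{kappa}
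There are classes $\kappa_m\in MU^{-2m}_{\T^{m+1}}$, with $\kappa_0=1$,
having the following property. If $\xi_0,\dots,\xi_r$ are the coordinate
characters of $\T^{r+1}$, and $\xi_{\leq j}=\xi_0\cdots\xi_j$, then
$$e(\xi_{\leq r})=\sum_{m=0}^r\ \sum_{0\leq j_0<\dots<j_m\leq r}
e(\xi_{j_0})\cdots e(\xi_{j_m})\,
\kappa_m(\xi_{\leq j_0},\dots,\xi_{\leq j_{m-1}},\xi_{\leq r}).$$
\end{lemma}

\begin{proof}
We use induction on $r$. Let $\delta$ be the left side minus the terms
with $m<r$. On $\ker\xi_i$ the terms containing $e(\xi_i)$ vanish, and the
others cancel by the identity for $r-1$. By (\ref{gysin}),
$\delta=e(\xi_0)\delta'$. Since $e(\xi_0)$ is not a zero divisor on
$\ker\xi_i$ for $i>0$, the class $\delta'$ still vanishes on these
subgroups. Continuing, we find that $\delta$ is divisible by
$e(\xi_0)\cdots e(\xi_r)$. The quotient defines $\kappa_r$, because
$\xi_{\leq0},\dots,\xi_{\leq r}$ is a basis for the characters.
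\end{proof}

To globalize this identity, fix integers $C\geq0$ and $N>2C$. Call a
subset of $\Z/N$ \emph{short} if it lies in an arc $\{a,a+1,\dots,a+C\}$.
A short set is linearly ordered, with $i<j$ when $j-i\in\{1,\dots,C\}$. In
particular $\Z/N$ permutes the nonempty short sets freely. Let
$O\subset\C^{\Z/N}$ be the open set of points $(t_i)$ whose vanishing
coordinates form a short set. The group $K=\T^N\rtimes\Z/N$ acts on $O$.
Let $\xi_i$ be the coordinate characters of $\T^N$. The equivariant
section $\prod t_i$ of $\lambda=\bigotimes\xi_i$ vanishes on a divisor
$H$, and pulls the Thom class back to a class $\theta\in MU^2_K(O,O-H)$.

Let $O^{(m)}$ be the disjoint union, over short sets $j_0<\dots<j_m$, of
the submanifolds $\{t_{j_0}=\dots=t_{j_m}=0\}$ of $O$. It has a proper
equivariant immersion $\iota_m$ into $O$, and carries equivariant line
bundles
$$\lambda_a=\xi_{j_{a-1}-C}\otimes\dots\otimes\xi_{j_{a-1}-1}\otimes
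\xi_{j_{a-1}},\qquad 1\leq a\leq m .$$
Near any point, the factors with $t_i\neq0$ are trivialized by $t_i$. The
others correspond to the branches of $H$ through that point, up to and
including the branch $j_{a-1}$.

\begin{lemma}\label{divisor}
In $MU^2_K(O,O-H)$ we have
$\theta=\sum_m\iota_{m*}\,\kappa_m(\lambda_1,\dots,\lambda_m,\lambda)$.
\end{lemma}

\begin{proof}
This is the stratification argument of Atiyah and Bott \cite{AtB}. Let
$\delta$ be the difference of the two sides. A point of $H$ whose
vanishing coordinates form the set $I$ has isotropy group $\T^I$. By Lemma
\ref{kappa}, $\delta$ restricts to zero in $MU^*_{\T^I}$ at that point.

Let $O_r$ be the open set where at most $r$ coordinates vanish, so that
$O_0=O-H$. Suppose that $\delta$ vanishes on $(O_{r-1},O_0)$. The closed
submanifold $O_r-O_{r-1}$ of $O_r$ is a disjoint union of pieces
$K/\T^I\times\R^{N-r}$, with normal representations $\C^I$. Hence on
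$(O_r,O_0)$ the class $\delta$ comes from an element
$$(y_I)\in MU^2_K(O_r,O_{r-1})\cong\bigoplus MU^{2-2r}_{\T^I}.$$
Restriction to a point of the piece indexed by $I$ gives
$y_I\prod_{i\in I}e(\xi_i)=0$, so $y_I=0$ by (\ref{gysin}). The lemma
follows by induction on $r$.
\end{proof}

\subsection{}
We now prove Theorem \ref{split}, beginning with the definition of $\Pi$.
Given pairs $(\alpha_a,k_a)\neq(0,0)$ for $1\leq a\leq m$, let
$$R=\M_0^{2+k_1}(V,\alpha_1)\times_V\dots\times_V\M_0^{2+k_m}(V,\alpha_m)$$
be the space of chains in which the second marked point of each map meets
the first marked point of the next. Its two ends map it to $V\times V$.
Let $\ell_a$ be the tangent line at the first marked point of the $a$th
map. For $m=0$ let $R$ be the diagonal. For line bundles $L_1,L_2$ on a
closed stably complex manifold $S$, consider
\begin{equation}\label{Pi}
\sum_{R}\rho\Bigl(\kappa_m(L_1\ell_1,\dots,L_1\ell_m,L_1L_2)\cap
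[S\times R]\Bigr)\prod_{a=1}^m q^{\alpha_a}v_{(k_a)}
\end{equation}
in $MU^{2d}_\Lambda(S\times V\times V)$. The sum is over all $m$ and all
sequences of pairs, and converges by Gromov compactness. By Theorem
\ref{rho}(iii) it is natural in $(S,L_1,L_2)$. Taking $S$ to be a product
of projective spaces shows that it equals $\Pi(e(L_1),e(L_2))$ for a
unique power series $\Pi$. By (C3), $\Pi$ is independent of $J$.

Fix $S\to\M'$, $\alpha$ and $k$, and put
$$M=\M_g^{n+k}(V,\alpha),\qquad M'=\M'\times_{\M_g^n}M .$$
The coefficient of $q^\alpha v_{(k)}$ in $\mu^*\tau_g^n(S)$ is
$\rho[S\times_{\M'}M']$. A point of $M'$ is a stable map together with a
node of the stabilized $n$-pointed curve, whose two branches are ordered.
Over this node lies a chain of $r\geq0$ spheres, possibly with trees
attached, running from the first branch to the second. The $r+1$ nodes of
the chain are thus ordered. Each determines a local branch of the boundary
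divisor of $\fM_g^{n+k}$, and so a line bundle with a section, its
smoothing parameter. Contracting the chain multiplies these parameters.
Their product is therefore the equation of $\M'$, and along $M'$ the
product of the line bundles is the normal bundle $L_1L_2$ of $\mu$.

Next we label the nodes. Choose a closed form $\omega'$ which tames $J$
and has integral periods. Put $C=\omega'(\alpha)+k$, and take $N>2C$. Give
the part of the curve between two consecutive nodes of the chain a weight,
equal to its $\omega'$-area plus the number of extra marked points on it.
By stability the weights are positive integers, and their sum is at most
$C$. Label the nodes by elements of $\Z/N$ whose successive differences
are the weights. The labels form a short set, with the correct order, and
they are unique up to translation.

At a nearby point of $M'$ the chain consists of those nodes which have not
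been smoothed, and the differences of their labels are unchanged. Let
$(\xi_i,t_i)$ be the line bundle and section of the node labelled $i$, or
$(\C,1)$ if there is no such node. After choosing metrics, these data
patch near $M'$ to a principal $K$-bundle with an equivariant map to $O$.
Extend both to a neighborhood in the chart. Cap the identity of Lemma
\ref{divisor} with the chart of $S\times_{\M'}M'$ from which the equation
$\prod t_i$ has been omitted. By \S 1.3 we get
\begin{equation}\label{expand}
[S\times_{\M'}M']=\sum_m\kappa_m(\lambda_1,\dots,\lambda_m,L_1L_2)\cap
[S\times_{\M'}M^{(m)}]
\end{equation}
in $D_*(S\times V^n)$. Here $M^{(m)}$ is the space of points of $M'$ with
$m+1$ chosen nodes in the chain, and its virtual structure is induced by
their smoothing parameters.

Cut the curves at the chosen nodes. By (C2), $M^{(m)}$ is the disjoint
union of fiber products $M^{\rm out}\times_{V\times V}R$, with $R$ as
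above. The factor $M^{\rm out}$ is one of the moduli spaces, or products
of two moduli spaces, which occur in $\tau'$, and the map to $\M'$ is its
stabilization map. The union is over all ways of distributing $\alpha$ and
the $k$ extra points.

We claim that $\lambda_a\cong L_1\ell_a$ on this fiber product. The line
bundle of the node $j_{a-1}$ is $\ell'\ell_a$, where $\ell'$ is the
tangent line on the side facing the first branch. Cut the curve at this
node alone, and stabilize. The derivative $\ell'\to L_1$ of the
contraction is, in local coordinates, the product of the smoothing
parameters of the preceding nodes of the chain. Hence the product of their
line bundles is $L_1\ell'^{-1}$, which proves the claim.

The class $\kappa_m$ in (\ref{expand}) therefore involves only line
bundles on $S\times R$. Each term of (\ref{expand}) is thus the fiber
product, over the manifold $S\times V\times V$, of the classes
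$$[S\times_{\M'}M^{\rm out}]\qquad\mbox{and}\qquad
\kappa_m(L_1\ell_1,\dots,L_1\ell_m,L_1L_2)\cap[S\times R].$$
A fiber product is a Cartesian product followed by pullback along a
diagonal, so $\rho$ preserves it by Theorem \ref{rho}(ii,iii). Finally,
there are $k!/\prod k_i!$ ways to distribute the extra points into groups
of sizes $k_i$, and this number times $v_{(k)}$ is $\prod v_{(k_i)}$.
Summing over $\alpha$ and $k$ proves the theorem. \qed

\medskip
Only naturality and properties (i)--(iii) of $\rho$ were used. The proof
therefore applies also to the map $D_*\to MU_*\otimes\Q$ defined by
virtual Chern numbers, which underlies the rational theories of
\cite{Mor,CG}.

\subsection{}
A class in $MU^*_\Lambda(V^{r+1})$ defines a map
$\MU_\Lambda(V)^{\wedge r}\to\MU_\Lambda(V)$: multiply, and take the trace
along the first $r$ factors. Composition of such maps corresponds to
contraction of classes. We indicate factors of $V$ by subscripts, and take
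the trace along repeated ones. All these classes have even degree, so no
signs arise. Put $\tau=\tau_0^3$ and $\eta=\Pi(0,0)$, and let $*$ be the
product defined by $\tau_{12a}\eta_{a3}$.

\begin{corollary}\label{ring}
The product $*$ makes $\MU_\Lambda(V)$ a homotopy commutative, homotopy
associative ring spectrum with unit. It deforms the cup product. The class
$\eta$ is symmetric and invertible under contraction, and the form $b$
defined by its inverse satisfies $b(x*y,x')=b(x,y*x')$.
\end{corollary}

\begin{proof}
The class $\tau$ is symmetric, so $*$ is commutative. By Theorem
\ref{split}, $\tau_{12a}\eta_{ab}\tau_{b34}$ is the restriction of
$\tau_0^4$ to a point. Since $\M_0^4$ is connected, this class is
symmetric in all four indices. Now $(x*y)*x'$ is defined by
$\tau_{12a}\eta_{ab}\tau_{b3c}\eta_{c4}$, which is thus symmetric in
$1,2,3$. With commutativity, this gives associativity.

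Up to terms with $\omega(\alpha)+k>0$, both $\tau$ and $\eta$ are classes
of diagonals. So $*$ deforms the cup product, and geometric series invert
both $\eta$ and the operator $A(x)=1*x$. Put $\epsilon=A^{-1}(1)$, as
suggested in \cite[\S 2.3]{Mor}. Then
$A(\epsilon*x)=(1*\epsilon)*x=A(x)$, as an identity between classes on
$V\times V$. Thus $\epsilon$ is a unit.

Let $\beta$ be the trace of $\tau$ along one factor. It is symmetric and
invertible. The class $\beta_{1a}\eta_{ab}\beta_{b2}$ is a trace of the
four-point class, so it is symmetric, and hence so is $\eta$. Finally
$b(x*y,x')$ is the trilinear form defined by the symmetric class $\tau$.
\end{proof}

\subsection{}
Let $V$ be a point. The moduli spaces of genus zero are manifolds, so the
$\tau_0^n$ are the classes of \cite{Mor}; for example
$\tau_0^3=\sum[\M_0^{k+3}]v_{(k)}$. The coefficient of $v$ in (\ref{Pi})
comes from $R=\M_0^3$, and Lemma \ref{kappa} with $r=1$ gives
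$$\Pi(z,w)=1+\frac{(z+_{MU}w)-z-w}{zw}\,v+\cdots,\qquad
\eta=1-[\CP^1]v+\cdots,$$
where $+_{MU}$ is the universal formal group law. The coefficient of $v$
in the restriction of $\tau_0^4$ to a point is $[\CP^1]$, while in
$(\tau_0^3)^2$ it is $2[\CP^1]$. So the splitting formula of
\cite[Prop.~2.1]{Mor} does need the factor $\Pi$. Moreover the $\tau_0^n$
are units in this example, so $\Pi(e(L_1),e(L_2))$ is the only possible
factor. The form of Theorem \ref{split} is thus forced on any theory which
assigns to smooth moduli spaces their own cobordism classes.

\section{Some questions}

\subsection{}
The resolution $\Res$ is functorial for all isomorphisms, including
permutations of factors. Can the construction of \S 2 be refined to the
$E_\infty$ map sought in \cite{AB}? Does it extend to orbifolds with
corners, so as to give a Floer homotopy type over $MU$?

\subsection{}
For a nontrivial finite group $G$, the map $\rho$ sends the orbifold
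${\rm pt}/G$ to $0$ rather than to $1/|G|$. Like the invariants of
\cite{AB,BX1}, our classes therefore weight multiple covers differently
from the usual rational ones. They may also depend on the resolution
algorithm fixed in Appendix I. Is there a universal formula which converts
their rationalization into the theory of \cite{CG}?

\section*{Appendix I : resolution of products}

We prove Proposition \ref{res}. Koll\'ar \cite[4.4]{Kol} observes that a
\emph{strong} functorial resolution should not commute with products.
There is no conflict, since we ask for neither smooth centers nor simple
normal crossings. Step 2 below is a form of Ephraim's unique factorization
theorem for germs \cite{Eph}; see also \cite{HM}. We prove the version we
need.

\subsection*{I.1}
By Temkin's theorem \cite[Thm.~1.2.1]{Tem}, every reduced noetherian
quasi-excellent $\Q$-scheme has a finite sequence of blowups, with centers
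over its singular locus, which ends in a regular scheme. These sequences
are compatible with regular morphisms, up to omitting empty blowups.
Compare a step for a variety $X$ with a step for a variety $Y$ by their
order in the sequence for $X\sqcup Y$. This labels all steps, for all
varieties, by one totally ordered set $A$. The maps
${\rm Spec}\,\mathcal O^{\rm an}_{X,x}\to X$ are regular, so local
analytic isomorphisms preserve the labelled sequences.

A \emph{tower} on a reduced space is a finite sequence of blowups along
coherent ideals with nowhere dense zero sets, labelled by increasing
elements of $\mathbb N\times A$ in the lexicographic order. The ideals are
part of the data, but unit ideals may be inserted or omitted. Towers pull
back along flat maps. Two towers on the same space have a \emph{product}:
after aligning the labels, each stage is the join of the corresponding
stages (the closure of the graph of the bimeromorphic map between them),
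and each ideal is the product of the two inverse image ideals. This
operation is commutative and associative. For towers $\Tow$ on $X$ and
$\Tow'$ on $Y$, let $\Tow\boxtimes\Tow'$ be the product of their pullbacks
to $X\times Y$. Its stages are the Cartesian products of their stages.

We will construct, for each normal complex variety $X$, a tower $\Tow_X$
which ends in a smooth variety and is trivial over the smooth locus, such
that
\begin{enumerate}
\item[(a)] analytic isomorphisms between open subsets preserve the towers;
\item[(b)] $\Tow_{X\times Y}=\Tow_X\boxtimes\Tow_Y$.
\end{enumerate}
By (a), the last stages glue over any normal locally algebraic space, and
the proposition follows.

\subsection*{I.2}
Suppose that the towers have been constructed in dimensions less than $n$,
with (b) holding in total dimension less than $n$. Germs will be analytic
germs of normal varieties, with base point $0$. They are reduced and
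irreducible, so a map between germs of equal dimension which is bijective
on Zariski tangent spaces is an isomorphism.

\medskip\noindent
{\sc Step 1.} \emph{Let $f:X\times Y\to X'$ be a map of germs which
restricts to an isomorphism on $X\times0$, where $\dim X<n$. Then
$f^*\Tow_{X'}$ is the pullback of $\Tow_X$ along the projection.}

The map $(f,{\rm pr}_Y):X\times Y\to X'\times Y$ is an isomorphism over
$Y$, and by (a) it preserves the towers on each slice $X\times y$. Suppose
that it lifts to a given stage $\tilde X\times Y$, and let $I$ be the next
ideal on $\tilde X$. A function on $\tilde X\times Y$ whose restriction to
every slice lies in $I$ belongs to the ideal generated by $I$. Indeed,
since $Y$ is reduced, it vanishes on $W\times Y$ for each zero-dimensional
subspace $W$ of the subspace defined by $I$, and Krull's intersection
theorem applies. Using this for the isomorphism and for its inverse, we
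see that the next ideals correspond. Now continue up the tower.

\medskip\noindent
{\sc Step 2.} \emph{If a germ $X$ of dimension $n$ is identified
analytically with both $X_1\times X_2$ and $Y_1\times Y_2$, all four
factors having positive dimension, then
$\Tow_{X_1}\boxtimes\Tow_{X_2}=\Tow_{Y_1}\boxtimes\Tow_{Y_2}$.}

By Artin approximation \cite[\S 2]{Art} there is an \'etale-local
algebraic isomorphism $X_1\times X_2\cong Y_1\times Y_2$ with the same
derivative as the given one. The two differ by an automorphism tangent to
the identity, which preserves $\Tow_{X_1}\boxtimes\Tow_{X_2}$ by Step 1.
So we may assume that the identification is algebraic.

Let $W\subset T_0X$ be the space of values at $0$ of derivations of
$\mathcal O_X$. It is the sum of the corresponding spaces for the factors.
Suppose first that $W\neq0$. The flow of a derivation which is nonzero at
$0$ splits a germ as the product of $\C$ and a transverse hyperplane
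section. Split off as many lines as possible from each factor. This gives
$X\cong X'\times\C^a$ and $X\cong Y'\times\C^a$, where in both cases
$0\times\C^a$ has tangent space $W$. By the inductive hypothesis, our two
towers are the pullbacks of $\Tow_{X'}$ and $\Tow_{Y'}$. The projection to
$Y'$, restricted to $X'\times0$, is bijective on tangent spaces. Step 1
shows that the towers agree.

Suppose now that $W=0$. Regard the factors as subgerms of $X$, with
projections $p_i:X\to X_i$ and $q_j:X\to Y_j$. We have
$\Omega_X=p_1^*\Omega_{X_1}\oplus p_2^*\Omega_{X_2}$. Since the external
tensor product of coherent sheaves is exact,
$${\mathcal H}om(p_2^*\Omega_{X_2},p_1^*\Omega_{X_1})=
p_1^*\Omega_{X_1}\otimes p_2^*{\rm Der}(X_2).$$
All derivations of $X_2$ vanish at $0$. So at every point
$x\in X_1\times0$, the transpose of any endomorphism of $\Omega_X$
preserves the subspace $T_xX_1$ of $T_xX$.

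Apply this to the two projectors given by $Y_1\times Y_2$. It follows that
the generic ranks $r_1,r_2$ of $q_1,q_2$ on $X_1$ add up to $\dim X_1$.
Since $q_j$ is algebraic and $X_1$ is irreducible, $q_j(X_1)$ lies in an
analytic branch $Z_{1j}$ of an algebraic subset of $Y_j$ of dimension
$r_j$. Then $X_1\subset Z_{11}\times Z_{12}$. Both are irreducible of the
same dimension, so they are equal. In particular $Z_{1j}=X_1\cap Y_j$.
This germ is normal, being a factor of $X_1$, and algebraic, because
branches are defined \'etale locally.

The same reasoning applies to all four factors. With $Z_{ij}=X_i\cap Y_j$
we get $X_i=Z_{i1}\times Z_{i2}$ by means of $(q_1,q_2)$, and
$Y_j=Z_{1j}\times Z_{2j}$ by means of $(p_1,p_2)$. By the inductive
hypothesis our two towers are
$$\prod_{i,j}(q_jp_i)^*\Tow_{Z_{ij}}\qquad\mbox{and}\qquad
\prod_{i,j}(p_iq_j)^*\Tow_{Z_{ij}} .$$
The maps $q_jp_i$ identify $X$ with $\prod Z_{ij}$, with the subgerms
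$Z_{ij}$ as axes. The map $p_iq_j:X\to Z_{ij}$ is the identity on the axis
$Z_{ij}$. By Step 1 the two products agree term by term.

\medskip\noindent
{\sc Step 3.} Let $X$ be a normal variety of dimension $n$. Let $X^\circ$
be the set of points at which its germ is a product of two germs of
positive dimension. By Artin approximation such a decomposition also
exists \'etale locally, so $X^\circ$ is Zariski open. By Step 2 the
product towers on a finite \'etale cover agree on overlaps, so they
descend to a tower on $X^\circ$. Extend it to $X$ by replacing each center
in turn with its scheme-theoretic closure. The last stage is smooth over
$X^\circ$. Append Temkin's sequence for this last stage, with labels in
$\{n\}\times A$, and call the result $\Tow_X$. The appended steps do
nothing over $X^\circ$.

Analytic isomorphisms preserve $X^\circ$, and by Step 2 they preserve the
tower over it. They preserve the closures, whose formation commutes with
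the flat maps from spectra of analytic local rings. They also preserve
Temkin's sequence. This proves (a). If $X$ is a product of two varieties
of positive dimension, then $X^\circ=X$, and (b) holds by construction.
This completes the induction. \qed

\section*{Appendix II : charts for projective varieties}

Let $V$ be a smooth projective variety. We construct virtual structures
satisfying (C1) and (C2), which are all that Theorem \ref{split} and
Corollary \ref{ring} require.

\subsection*{II.1}
The stack $M$ of stable maps has a quasi-smooth derived enhancement
${\bf M}$ of the dimension stated in (C1). It is open in the derived stack
of maps from the universal curve over $\fM_g^n$ to $V$ \cite{STV}. A glued
curve is a pushout, and mapping stacks turn pushouts into fiber products.
So the two descriptions in (C2) define the same derived stack.

By \cite[App.~A]{GP}, $M$ embeds in a smooth Deligne-Mumford stack $A$,
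the quotient of a smooth variety by a projective linear group. The
embedding is defined by the marked points, and by direct images of ample
line bundles on the curve with no higher cohomology. It is therefore
defined on ${\bf M}$ as well. So it suffices to attach a canonical virtual
structure to every proper quasi-smooth ${\bf M}$ which admits a
representable unramified map to a smooth Deligne-Mumford quotient stack
$A$, compatibly with products and with derived pullback along immersions
of smooth stacks.

\subsection*{II.2}
Reducing the structure group to a maximal compact subgroup along $M$ gives
an orbifold $U$, \'etale over $A$, which contains $M$. Locally ${\bf M}$
is the derived zero set of a holomorphic map $s_i$ from $U$ to $\C^r$, and
this trivializes the normal bundle $\mathcal N$ of ${\bf M}\to A$. An
equivalence of Koszul complexes shows that two such maps satisfy
$s_j=g_{ji}s_i$, where the matrix $g_{ji}$ restricts on $M$ to the change
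of trivialization.

Extend $\mathcal N$ to a smooth complex bundle $E$ on $U$. Call a section
$s$ of $E$ \emph{admissible} if near each point of $M$ it equals $g_is_i$,
where $g_i$ is a continuous frame extending the given trivialization.
Admissible sections exist by a partition of unity, they form a convex set,
and near $M$ they vanish exactly on $M$. So $(U,E,s)$ is a well-defined
virtual structure, given $A$. It is compatible with products.

Suppose that ${\bf M}'$ is the derived pullback of ${\bf M}$ along an
immersion with normal bundle $\nu$. Its local equations in $A$ are the
$s_i$, together with extensions of the equations of the immersion. Its
normal bundle is an extension of $\mathcal N$ by $\nu$. After splitting
this extension continuously, an admissible section can be taken of the
form $(s,t)$, with $t$ as in \S 1.2. Thus $M'$ receives the induced
structure.

It remains to check independence of $A$. Two choices are dominated by
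their product, so suppose that $A'\to A$ is smooth. Near $M$, identify the
submersion $U'\to U$ with the total space of a vector bundle $Q$, with
fiber coordinate $y$, so that $M$ lies in the graph of a small continuous
section $y_0$. As above there is an admissible section $(s,t)$ of
$E\oplus Q$. Over $s^{-1}(0)$, the section $t$ is $y-y_0$ multiplied by a
matrix close to the identity. Deform $t$ linearly to $y-y_0$, and then
deform $y_0$ to zero. This is a bordism with zero set $M\times[0,1]$,
ending in the stabilization of $(U,E,s)$ by $Q$.

Since the structure is canonical, it is invariant under permutations of
the marked points. When ${\bf M}$ is smooth, as it is for constant maps of
genus zero, we may take $A={\bf M}$. This proves (C1) and (C2). \qed

\end{document}
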